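\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cstar}[1]{C^*_\lambda(#1)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Primitivity of the group algebras of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bleak and Juschenko combine averaging over conjugates, ping-pong and
non-amenability to find an invertible element in an ideal of the reduced
$C^*$-algebra of Thompson's group $T$. We run this scheme with the operator
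norm replaced by the size of the support, and so solve the primitivity and
semiprimitivity problems for non-amenable groups whose group algebra is
strongly prime. If $G$ is such a group and $K$ is the field, then $KG$ is
semiprimitive; for countable $G$ it is primitive exactly when $K$ is countable
or all non-trivial conjugacy classes of $G$ are infinite. In particular, every
countable $C^*$-simple group has a primitive group algebra over every field.
No free subgroups are needed, so this applies to free Burnside groups of large
odd exponent. We also show that $\Q G$ is semiprimitive whenever it has no
zero divisors, and that the group algebras of Thompson's group $F$ are
primitive.
\end{abstract}

\section{Introduction}

Two old problems about the group algebra $KG$ of an infinite group $G$ over a
field $K$ ask whether it has enough simple modules (see \cite{PassmanBook} for
the background). The \emph{primitivity problem}, which goes back to Kaplansky
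\cite{Kaplansky}, asks when $KG$ has a faithful simple module. The
\emph{semiprimitivity problem} asks when the Jacobson radical $J(KG)$ is zero.
Amitsur \cite{Amitsur} settled the second problem for fields of characteristic
zero which are not algebraic over $\Q$, and reduced the rest of characteristic
zero to $K=\Q$. That case has remained open, as has positive characteristic.

The first primitive group algebras were found by Formanek and Snider
\cite{FS}, and the problem for polycyclic groups was completed by Roseblade
\cite{Roseblade2}. On the non-amenable side, Formanek \cite{Formanek} treated
free products by constructing a proper left ideal which is comaximal with every
non-zero ideal. Alexander and Nishinaka \cite{AN} turned his method into a
combinatorial criterion for groups with free subgroups. This was verified by
Solie \cite{SolieHyp} for non-elementary torsion-free hyperbolic groups, and by
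Abbott and Dahmani \cite{AD} for acylindrically hyperbolic groups without
non-trivial finite normal subgroups. All of these arguments depend on free
subgroups. For Thompson's group $F$, which has no non-abelian ones,
primitivity is recorded as open in \cite{SolieF}.

The theory of the reduced $C^*$-algebra $\cstar{G}$ started from free subgroups
too, in the work of Powers \cite{Powers}, but it no longer depends on them. We
follow the scheme that Bleak and Juschenko \cite{BJ} use for Thompson's group
$T$. They average an element of an ideal over conjugates which leave one of its
terms in place, and they use ping-pong to make other terms small. The
non-amenability of $F$ supplies the margin needed to conclude that the average
is invertible.

Our version runs as follows. We measure an element of $KG$ by the number of
cosets of a subgroup $H$ which meet its support. This makes sense over any
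field. Averaging shows that every non-zero ideal $I$ contains finitely many
elements which, taken together, do not shrink supports; the terms left in
place are now those lying in $H$. Non-amenability, through a construction of
Bartholdi \cite{Bartholdi}, gives two matrices over $KG$ which play ping-pong
and expand supports. Together these produce a matrix $Y$ over $I$ for which
$1-Y$ is \emph{not} invertible. Ping-pong leaves enough room to do this for
countably many ideals at once, and that is what Formanek's method requires.

Following Handelman and Lawrence \cite{HL}, a ring is \emph{strongly prime} if
every non-zero ideal contains a finite subset whose left annihilator is zero.
Every domain is strongly prime, and every strongly prime ring is prime. A group
is \emph{ICC} if every element other than $e$ has infinitely many conjugates.
Here is our main result.

\begin{theorem}\label{main}
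Let $G$ be a non-amenable group and $K$ a field such that $KG$ is strongly
prime. Then $KG$ is semiprimitive. If $G$ is countable, then $KG$ is primitive
if and only if $K$ is countable or $G$ is ICC.
\end{theorem}

Thus both problems are settled for countable non-amenable groups whose group
algebra has no zero divisors. The hypothesis also holds for many groups with
torsion. Recall that $G$ is \emph{$C^*$-simple} if $\cstar{G}$ is simple.

\begin{corollary}\label{cstar}
Let $G$ be a $C^*$-simple group and $K$ any field. Then $KG$ is semiprimitive,
and it is primitive if $G$ is countable.
\end{corollary}

This contains the results on hyperbolic and acylindrically hyperbolic groups
quoted above, for countable groups. It also covers, for instance, the free
Burnside groups of large prime exponent $p$ over fields of characteristic $p$.
For Amitsur's problem we obtain the following, with no assumption on
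amenability.

\begin{corollary}\label{amitsur}
If $\Q G$ has no zero divisors, then $KG$ is semiprimitive for every field $K$
of characteristic zero.
\end{corollary}

We do not solve either problem for arbitrary groups. Remark \ref{sharp} shows
that neither hypothesis of Theorem \ref{main} can be dropped.

The paper is organised as follows.

Section \ref{modules} introduces two conditions on supports and deduces Theorem
\ref{main} from them, granting Lemmas \ref{verify} and \ref{ping-pong}.

In Section \ref{averaging} we verify the two conditions by averaging on the
Furstenberg boundary. This is Lemma \ref{verify}.

In Section \ref{pong} we recall Bartholdi's construction and prove the
quantitative form of it that we need, Lemma \ref{ping-pong}.

Section \ref{applications} contains the proofs of the corollaries, further
applications, and a variant of the argument for $F$ which does not use its
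non-amenability.

Section \ref{questions} lists some problems left open.

\section{Non-amenability of $G$ and simple modules over its group algebra}
\label{modules}

We write $R=KG$. Ideals are two-sided and modules are left modules; the side
does not matter, because of the anti-automorphism $g\mapsto g^{-1}$. For
$x\in R$ we write $x(g)$ for the coefficient of $g$, and $\supp(x)$ for the set
of $g$ with $x(g)\neq0$. The elements of $R^d$ are rows, on which matrices act
from the right.

Fix a subgroup $H$ of $G$, and let $\Omega=H\backslash G$ with its right
$G$-action. For $r\in R$ and a coset $\omega\in\Omega$, put
$r_\omega=\sum_{g\in\omega}r(g)g$. For a row $r\in R^d$, define $r_\omega$
entry by entry, and put
\[
\Supp(r)=\{\omega\in\Omega\mid r_\omega\neq0\},\qquad \|r\|=|\Supp(r)|.
\]
Then $\|r+r'\|\leq\|r\|+\|r'\|$, and $\|r\|=0$ only for $r=0$. For $x\in R$ we
have
\begin{equation}\label{product}
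(rx)_\omega=\sum_{s\in G}x(s)\,r_{\omega s^{-1}}\,s .
\end{equation}
In particular, $\Supp(rg)=\Supp(r)g$ for $g\in G$.

Our first condition concerns $H$ alone, and the second concerns an ideal $I$ of
$R$.

\begin{condition}\label{doubling}
There is a finite set $S_0\subset G$ such that $|XS_0|\geq2|X|$ for every
finite set $X\subset\Omega$.
\end{condition}

\begin{condition}\label{no-shrinking}
There are $c_1,\ldots,c_m\in I$, not necessarily distinct, such that
\[
\sum_{i=1}^m\|rc_i\|\geq\|r\|\qquad\text{for all } d\geq1 \text{ and } r\in R^d.
\]
\end{condition}

\begin{theorem}\label{simple-module}
Suppose that Condition \ref{doubling} holds, and that each of the ideals
$I_1,I_2,\ldots$ satisfies Condition \ref{no-shrinking}. Then there is a simple
$R$-module which is annihilated by none of them.
\end{theorem}

\begin{proof}
By Lemma \ref{ping-pong} there are $d\geq1$ and matrices
$W_1,W_2,\ldots\in M_d(R)$ such that
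\begin{equation}\label{expansion}
\Big\|\sum_k u_kW_k\Big\|\geq3\sum_k\|u_k\|
\end{equation}
whenever $u_1,u_2,\ldots\in R^d$ and only finitely many $u_k$ are non-zero.
Let $c_{n,1},\ldots,c_{n,m_n}\in I_n$ be given by Condition
\ref{no-shrinking}. Choose pairwise distinct positive integers $k(n,i)$, and
put
\[
Y_n=\sum_{i=1}^{m_n}c_{n,i}W_{k(n,i)}\in M_d(I_n),\qquad
N=\sum_{n\geq1}R^d(1-Y_n).
\]
The set $N$ is a submodule of $R^d$. If $r_1,r_2,\ldots\in R^d$ and only
finitely many are non-zero, then
\[
\Big\|\sum_n r_nY_n\Big\|
=\Big\|\sum_{n,i}(r_nc_{n,i})W_{k(n,i)}\Big\|
\geq3\sum_{n,i}\|r_nc_{n,i}\|\geq3\sum_n\|r_n\| .
\]
Hence $\|\sum_n r_n(1-Y_n)\|\geq2\sum_n\|r_n\|$, and so every non-zero element
$v$ of $N$ has $\|v\|\geq2$. The standard basis vectors $e_1,\ldots,e_d$ have
$\|e_j\|=1$. Therefore $M=R^d/N$ is non-zero.

Modulo $N$ we have $e_j\equiv e_jY_n\in I_nR^d$ for all $j$ and $n$, so
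$I_nM=M$. Being finitely generated, $M$ has a simple quotient $M'$, and
$I_nM'=M'$ for every $n$.
\end{proof}

To deal with uncountable fields we need a known consequence of the
$\Delta$-methods of \cite{PassmanPrim,PassmanBook}. We include its proof.

\begin{lemma}\label{prime-field}
Let $G$ be ICC and let $K_0$ be the prime field of $K$. Then every non-zero
ideal $I$ of $KG$ contains a non-zero element of $K_0G$.
\end{lemma}

\begin{proof}
Choose $0\neq x=\sum_{i=1}^m\alpha_ix_i\in I$, with $\alpha_i\in K$ and
$x_i\in K_0G$, so that $m$ is minimal. The $\alpha_i$ are then linearly
independent over $K_0$. After multiplying by a group element, we may assume
$x_1(e)\neq0$. For every $g\in G$ the element
\[
x_1gx-xgx_1=\sum_{i\geq2}\alpha_i(x_1gx_i-x_igx_1)
\]
lies in $I$, so it vanishes by minimality. Thus
$(g^{-1}x_1g)x_i=(g^{-1}x_ig)x_1$ for all $i$ and $g$.

Let $S$ be the union of the supports of the $x_i$. By B.~H.~Neumann's lemma, a
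group is not a finite union of cosets of subgroups of infinite index. So we can
choose $g$ with $g^{-1}sg\notin SS^{-1}$ for all $s\in S\setminus\{e\}$.
Comparing the coefficients on $S$ now gives $x_1(e)x_i=x_i(e)x_1$. Hence $x$ is
a non-zero scalar multiple of $x_1$, and $x_1\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{verify} there is a subgroup $H$ for which Condition
\ref{doubling} holds and every non-zero ideal satisfies Condition
\ref{no-shrinking}. So Theorem \ref{simple-module} applies to any sequence of
non-zero ideals. The ideal $J(R)$ annihilates every simple module, and
therefore $J(R)=0$.

Now let $G$ be countable. If $K$ is countable, let $I_1,I_2,\ldots$ be the
ideals generated by the non-zero elements of $R$. If $G$ is ICC, let them be
the ideals of $R$ generated by the non-zero elements of $K_0G$. In both cases
every non-zero ideal contains some $I_n$, in the second case by Lemma
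\ref{prime-field}. The simple module given by Theorem \ref{simple-module} is
then faithful.

The converse is well known \cite{PassmanPrim}. Suppose that $K$ is uncountable
and that some $g\neq e$ has finitely many conjugates. Their sum $z$ is central
and is not a scalar. As $R$ is prime, the elements with finite conjugacy class
form a torsion-free abelian group, by Connell's theorem
\cite[Chapter 4]{PassmanBook}. So $z$ is transcendental over $K$. By Schur's
lemma, a faithful simple module would be a vector space over $K(z)$. This is
impossible, since a simple module has countable dimension over $K$ and $K(z)$
does not.
\end{proof}

\section{Powers' averaging on the Furstenberg boundary}\label{averaging}

Let $\partial G$ be the Furstenberg boundary of $G$, a compact Hausdorff space
on which we let $G$ act from the right. We use the following facts, for which
see Kalantar and Kennedy \cite{KK} and Breuillard, Kalantar, Kennedy and Ozawa
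\cite{BKKO}.
\begin{enumerate}
\item[(B1)] The weak$^*$ closure of the orbit of any probability measure on
$\partial G$ contains every point mass.
\item[(B2)] The space $\partial G$ has a basis of clopen sets, and the set of
fixed points of each element of $G$ is open.
\item[(B3)] Point stabilisers are amenable, and $\partial G$ is a single point
if and only if $G$ is amenable.
\item[(B4)] The group $G$ is $C^*$-simple if and only if it acts freely on
$\partial G$.
\end{enumerate}

The next lemma is the dynamical form of Powers' averaging. It is the mechanism
behind the characterisation of $C^*$-simplicity by Haagerup \cite{Haagerup} and
Kennedy \cite{Kennedy}.

\begin{lemma}\label{powers}
Let $U\subset\partial G$ be non-empty and clopen, and let $\varepsilon>0$.
There are $g_1,\ldots,g_n\in G$ such that for every finite set
$X\subset\partial G$, some $j$ satisfies $|Xg_j\setminus U|\leq\varepsilon|X|$.
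\end{lemma}

\begin{proof}
Put $f_g(z)=1_U(zg)$. Suppose that no convex combination of the functions $f_g$
is everywhere greater than $1-\varepsilon$. By the Hahn--Banach theorem there
is then a probability measure $\nu$ with $\int f_g\,d\nu\leq1-\varepsilon$ for
all $g$. This contradicts (B1), since $1_U$ is continuous and $U\neq\emptyset$.

So such a convex combination exists, and we may take its weights to be
rational. Allowing repetitions, we get $g_1,\ldots,g_n$ such that each
$z\in\partial G$ has $zg_j\notin U$ for at most $\varepsilon n$ indices $j$.
Summing over $z\in X$ gives $\sum_j|Xg_j\setminus U|\leq\varepsilon n|X|$.
\end{proof}

For the rest of this section $H$ is the stabiliser of a point
$z_0\in\partial G$, and we identify $\Omega$ with the orbit $z_0G$. Let
$E\colon KG\to KH$ be the map which discards the terms outside $H$.

\begin{lemma}\label{verify}
If $G$ is non-amenable, then Condition \ref{doubling} holds. If $KG$ is
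strongly prime, or if $KH$ is a domain, then every non-zero ideal of $KG$
satisfies Condition \ref{no-shrinking}.
\end{lemma}

\begin{proof}
Let $G$ be non-amenable. By (B1) and (B3) there is no invariant probability
measure on $\partial G$, so this space is infinite. Choose three disjoint
non-empty clopen sets $U_1,U_2,U_3$. Apply Lemma \ref{powers} to each of them
with $\varepsilon=1/3$, and let $S_0$ consist of all the resulting group
elements. For a finite set $X$, the set $XS_0$ has at least $\frac23|X|$ points
in each $U_i$. This gives Condition \ref{doubling}.

Now let $I$ be a non-zero ideal. We claim that there are $x_1,\ldots,x_m\in I$
such that
\begin{equation}\label{injective}
r\in R\ \text{ and }\ rE(x_1)=\cdots=rE(x_m)=0\qquad\Longrightarrow\qquad r=0.
\end{equation}
If $KH$ is a domain, then any one element $x_1\in I$ with $x_1(e)\neq0$ will
do, because $R$ is a free right $KH$-module. If $R$ is strongly prime, take a
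finite subset of $I$ with zero left annihilator. Each of its elements $y$ is a
finite sum $y=\sum_gE(yg^{-1})g$, where $g$ runs over representatives of the
cosets $Hg$ that meet $\supp(y)$. Let the $x_i$ be all the elements $yg^{-1}$
arising in this way. If $r$ annihilates every $E(x_i)$, then it annihilates
every $y$. This proves the claim.

Let $S$ be the union of the supports of the $x_i$. By (B2) there is a clopen
neighbourhood $U$ of $z_0$ such that every $s\in S\cap H$ fixes $U$ pointwise,
and $Us\cap U=\emptyset$ for every $s\in S\setminus H$. Let $g_1,\ldots,g_n$ be
given by Lemma \ref{powers} for this $U$ and for
$\varepsilon=1/(2+2|S|)$.

Take $r\in R^d$. Choose $j$ so that the row $r'=rg_j$, with $X=\Supp(r')$, has
$|X\setminus U|\leq\varepsilon|X|$. Call a point of $X$ \emph{good} if it lies
in $U$ and not in $(X\setminus U)S$. There are at least
\[
|X|-(1+|S|)\varepsilon|X|=\tfrac12\|r\|
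\]
good points. Let $\omega$ be one of them, and let $s\in S$. If $s\in H$, then
$\omega s^{-1}=\omega$. If $s\notin H$, then $\omega s^{-1}$ is not in $U$, by
the choice of $U$, and it is not in $X\setminus U$, since $\omega$ is good. In
this case $r'_{\omega s^{-1}}=0$. Equation \eqref{product} therefore gives
\[
(r'x_i)_\omega=r'_\omega E(x_i).
\]
By \eqref{injective}, applied to a non-zero entry of $r'_\omega$, this is
non-zero for some $i$. We conclude that
\[
\sum_{i=1}^m\sum_{j=1}^n\|rg_jx_i\|\geq\tfrac12\|r\| .
\]
The elements $g_jx_i$ lie in $I$ and do not depend on $d$ or $r$. Listing each
of them twice gives Condition \ref{no-shrinking}.
\end{proof}

The elements $c_i$ in Condition \ref{no-shrinking} have zero common left
annihilator. So the condition holds for all non-zero ideals precisely when $KG$
is strongly prime, and we also obtain the following.

\begin{corollary}\label{stabiliser}
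If $KH$ is a domain, where $H$ is the stabiliser of a point of $\partial G$,
then $KG$ is strongly prime.
\end{corollary}

\section{A Ping-Pong Lemma for matrices over a group algebra}\label{pong}

Bartholdi \cite{Bartholdi} proved that if $G$ is non-amenable, then some free
$KG$-module of finite rank embeds in one of smaller rank. The construction
below is his, including the system of sets in Lemma \ref{cycles}. We need it on
a coset space, and with a lower bound on the size of the image in place of
injectivity, so we give the whole argument. In this section $H$ is again an
arbitrary subgroup.

\begin{lemma}\label{cycles}
Let $S$ be a set with $n$ elements, let $h_n=1+\frac12+\cdots+\frac1n$, and let
$d=n!\,h_n$. There are subsets $T_1,\ldots,T_d$ of $S$, not necessarily
distinct, such that whenever $s\in P\subset S$, exactly $n!/|P|$ indices $c$
satisfy $T_c\cap P=\{s\}$.
\end{lemma}

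\begin{proof}
List the orbits of all the permutations of $S$, with multiplicity. A set with
$k\geq1$ elements is an orbit of $(k-1)!(n-k)!$ permutations, so the list has
length $\sum_k\binom nk(k-1)!(n-k)!=d$. Deleting the letters outside $P$ from
the cycle notation gives a map $\Sym(S)\to\Sym(P)$ whose fibres all have the
same size. The orbit of $s$ meets $P$ only in $s$ exactly when the image fixes
$s$. This happens for $n!/|P|$ permutations.
\end{proof}

\begin{lemma}\label{ping-pong}
Suppose that Condition \ref{doubling} holds. Then there are $d\geq1$ and
$A,B\in M_d(R)$ such that
\begin{equation}\label{two-players}
\|uA+vB\|\geq3(\|u\|+\|v\|)\qquad\text{for all }u,v\in R^d.
\end{equation}
The matrices $W_k=AB^{k-1}$, $k\geq1$, satisfy \eqref{expansion}.
\end{lemma}

\begin{proof}
Put $S=S_0^\ell$ and $n=|S|$. Then $|XS|\geq2^\ell|X|$ for finite
$X\subset\Omega$, while $h_n\leq1+\ell\log|S_0|$. Fix $\ell$ so large that
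\[
|XS|\geq8h_n|X|\qquad\text{for all finite }X\subset\Omega,
\]
and take $d$ and $T_1,\ldots,T_d$ from Lemma \ref{cycles}.

\medskip
\noindent\emph{Case: $K$ has at least $nd$ elements.}
Choose pairwise distinct scalars $t_{s,c}\in K$, for $s\in S$ and
$1\leq c\leq d$. For a row $z=(z^1,\ldots,z^{2d})\in R^{2d}$ and $t\in K$,
write $z[t]=\sum_jt^{j-1}z^j\in R$. If $z\neq0$, then $z[t]=0$ for fewer than
$2d$ values of $t$, as one sees by looking at the coefficient of a single group
element. Define an $R$-linear map $\Phi\colon R^{2d}\to R^d$ by letting the
$c$-th entry of $\Phi(z)$ be
\[
\Phi(z)^c=\sum_{s\in T_c}z[t_{s,c}]\,s .
\]

Fix $z$ and put $X=\Supp(z)$. For $\omega\in XS$, let
$P(\omega)=\{s\in S\mid\omega s^{-1}\in X\}$. For $\xi\in X$, call a pair
$(s,c)$ \emph{private to $\xi$} if $T_c\cap P(\xi s)=\{s\}$. For such a pair,
only one term contributes to the component of $\Phi(z)^c$ at $\xi s$:
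\begin{equation}\label{private}
(\Phi(z)^c)_{\xi s}=z_\xi[t_{s,c}]\,s .
\end{equation}
By Lemma \ref{cycles}, the number of triples $(\xi,s,c)$ with $(s,c)$ private
to $\xi$ is
\[
\sum_{\xi\in X}\sum_{s\in S}\frac{n!}{|P(\xi s)|}
=\sum_{\omega\in XS}\ \sum_{s\in P(\omega)}\frac{n!}{|P(\omega)|}=n!\,|XS| .
\]
Distinct triples give distinct pairs $(\xi s,c)$, because such a pair
determines $s$ as the only element of $T_c\cap P(\xi s)$. For each $\xi\in X$
we have $z_\xi\neq0$, so \eqref{private} vanishes for fewer than $2d$ of the
pairs private to $\xi$. Hence at least $n!\,|XS|-2d|X|$ pairs $(\omega,c)$ have
$(\Phi(z)^c)_\omega\neq0$. Each $\omega$ occurs in at most $d$ of them, and so
\[
\|\Phi(z)\|\geq\frac{|XS|}{h_n}-2|X|\geq6\|z\| .
\]
Write $\Phi(u,v)=uA+vB$ for $u,v\in R^d$. Since $2\|(u,v)\|\geq\|u\|+\|v\|$, we
obtain \eqref{two-players}.

\medskip
\noindent\emph{Case: $K$ has fewer than $nd$ elements.}
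Apply the first case to a large enough finite extension $K'$ of $K$, of degree
$f$. A basis of $K'$ over $K$ identifies $(K'G)^d$ with $R^{df}$ as a left
$R$-module, and this identification preserves $\Supp$. Right multiplication by
a matrix over $K'G$ is $R$-linear, so it is given by a matrix in $M_{df}(R)$.
Thus \eqref{two-players} holds with $df$ in place of $d$.

\medskip
Finally, we have
\[
\sum_{k\geq1}u_kW_k=u_1A+\Big(\sum_{k\geq1}u_{k+1}W_k\Big)B .
\]
So \eqref{expansion} follows from \eqref{two-players} by induction on the
largest $k$ with $u_k\neq0$.
\end{proof}

\section{Applying Conditions \ref{doubling} and \ref{no-shrinking}, and a
variant for $F$}\label{applications}

\begin{proof}[Proof of Corollary \ref{cstar}]
We may assume $G\neq\{e\}$. By (B3) and (B4), $G$ is non-amenable, and the
stabiliser of a point of $\partial G$ is trivial. So $KG$ is strongly prime by
Corollary \ref{stabiliser}. A $C^*$-simple group has no non-trivial amenable
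normal subgroup, and is therefore ICC. Now apply Theorem \ref{main}.
\end{proof}

In particular, the following countable groups have primitive group algebras
over every field, since they are $C^*$-simple:
\begin{enumerate}
\item the non-cyclic free Burnside groups of large odd exponent \cite{OO};
\item the non-amenable Tarski monsters \cite{KK,BKKO};
\item the linear groups with no non-trivial amenable normal subgroup, such as
$\mathrm{PSL}_n(\Z)$ for $n\geq2$ \cite{BKKO};
\item Thompson's group $V$ \cite{LBMB}.
\end{enumerate}
By \cite{LBMB}, the groups $F$ and $T$ are $C^*$-simple if $F$ is non-amenable.
They therefore join the list on the strength of the recent preprint
\cite{OpenAI}; see also \cite{KL}. Nothing else in this paper depends on that
result.

\begin{proof}[Proof of Corollary \ref{amitsur}]
By Amitsur's theorem \cite{Amitsur}, it is enough to show that $J(\Q G)=0$. For
non-amenable $G$ this is part of Theorem \ref{main}.

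For amenable $G$ we use a standard spectral argument. Suppose that
$0\neq x\in J(\Q G)$, and put $y=x^*x\neq0$. The subgroup $G_0$ generated by
$\supp(x)$ is countable, amenable and torsion-free. By the theorem of Higson
and Kasparov \cite{HK} it satisfies the Baum--Connes conjecture, so
$\cstar{G_0}$ has no projections other than $0$ and $1$. The spectrum of $y$ is
thus a connected subset of $[0,\infty)$. It contains no non-zero rational
number $q$, because $q-y$ is invertible in $\Q G$. So the spectrum is a single
point, and $y$ is a non-zero scalar. This contradicts $y\in J(\Q G)$.
\end{proof}

Theorem \ref{main} can be applied even when it is not known whether $KG$ has
zero divisors.

\begin{corollary}
Let $G$ be a countable, torsion-free, non-amenable group whose amenable
subgroups are all elementary amenable. Then $KG$ is semiprimitive for every
field $K$, and it is primitive if and only if $K$ is countable or $G$ is ICC.
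\end{corollary}

\begin{proof}
By (B3), the stabiliser $H$ of a point of $\partial G$ is torsion-free and
elementary amenable. By the theorem of Kropholler, Linnell and Moody
\cite{KLM}, $KH$ is a domain. Apply Corollary \ref{stabiliser} and Theorem
\ref{main}.
\end{proof}

By the Tits alternative, this covers all countable torsion-free non-amenable
linear groups.

A further problem from \cite{Kaplansky} asks whether $G$ must be locally finite
when $J(KG)$ is the augmentation ideal. The next result reduces it to amenable
groups.

\begin{corollary}
If $G$ is non-amenable and $K$ is any field, then $J(KG)$ is not the
augmentation ideal.
\end{corollary}

\begin{proof}
Take $H=\{e\}$. Condition \ref{doubling} is then the familiar doubling form of
F\o lner's criterion for non-amenability. Let $r\in R^d$ and $X=\Supp(r)$.
Every point of $XS_0\setminus X$ lies in $\Supp(r(s-1))$ for some $s\in S_0$,
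so $\sum_{s\in S_0}\|r(s-1)\|\geq\|r\|$. Thus the augmentation ideal satisfies
Condition \ref{no-shrinking}. By Theorem \ref{simple-module} it acts
non-trivially on some simple module.
\end{proof}

For $F$ itself, commuting subgroups with disjoint supports can take the place
of Lemma \ref{ping-pong}. This answers the question recorded in \cite{SolieF}
without any appeal to non-amenability. We regard $F$ as a group of piecewise
linear homeomorphisms of $[0,1]$, acting on the left. It is bi-orderable
\cite{CFP} and ICC \cite{SolieF}. Because it is orderable, $KF$ is a domain,
and an element of $KF$ with two or more terms has no left inverse.

\begin{theorem}
The algebra $KF$ is primitive for every field $K$.
\end{theorem}

\begin{proof}
For an open interval $L\subset(0,1)$, let $F_L$ be the subgroup of elements
which are the identity outside $L$. We first show that every non-zero ideal $I$
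meets $KF_L$ non-trivially.

Take $x\in I$ with $x(e)\neq0$. Write $x=\sum_kx_k$, where $x_k$ collects the
terms with slope $2^k$ at $0$. Choose $0<a<b<2a$ so that every element of
$\supp(x)$ is linear on $[0,b]$, and choose $e\neq h\in F_{(a,b)}$. For
$g\in\supp(x_k)$, the element $h_k=ghg^{-1}$ depends only on $k$, and it lies
in $F_{(2^ka,2^kb)}$. So the $h_k$ are distinct, they commute, and
$x_kh=h_kx_k$. The map $D_k(y)=h_ky-yh$ preserves $I$, and
\[
D_k(px_l)=p(h_k-h_l)x_l
\]
whenever $p$ is a polynomial in the elements $h_j$. Applying $D_k$ to $x$ for
each $k\neq0$ with $x_k\neq0$, we find that $I$ contains
\[
\prod_{k\neq0,\ x_k\neq0}(h_k-h_0)\cdot x_0\neq0 .
\]
Every group element occurring here is the identity near $0$. Multiply by the
inverse of one of them, and repeat the argument at the endpoint $1$. This gives
a non-zero element of $I$ all of whose terms are the identity outside a compact
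subinterval of $(0,1)$. A conjugate of it lies in $KF_L$.

By Lemma \ref{prime-field}, there are non-zero ideals $I_1,I_2,\ldots$ such
that every non-zero ideal contains one of them. Choose pairwise disjoint open
intervals $L_n$ and elements $0\neq y_n\in I_n\cap KF_{L_n}$. After multiplying
by an element of $F_{L_n}$, we may assume $y_n(e)=0$. Then $1-y_n$ has no left
inverse, so the class $v_n$ of $1$ in $M_n=KF_{L_n}/KF_{L_n}(1-y_n)$ is
non-zero.

The groups $F_{L_n}$ generate their direct sum, which acts on the infinite
tensor product of the $M_n$ along the vectors $v_n$. Inducing to $F$, we obtain
a non-zero vector $v$ with $y_nv=v$ for all $n$. The cyclic module $M=KFv$
satisfies $I_nM=M$ for all $n$, so any simple quotient of it is faithful.
\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{main} fails without non-amenability. If $G=\Z^2\rtimes\Z$ is
defined by a hyperbolic matrix and $K$ is finite, then $G$ is ICC and $KG$ is a
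domain, but all simple $KG$-modules are finite-dimensional \cite{Roseblade1}.

It also fails if ``strongly prime'' is weakened to ``prime''. Let $Q$ be the
restricted wreath product of $\Z/p\Z$ by an infinite elementary abelian
$p$-group, let $G$ be the direct product of $Q$ with a free group of rank two,
and let $K$ have characteristic $p$. Then $G$ is non-amenable and ICC, so $KG$
is prime. However, the augmentation ideal of $KQ$ generates a non-zero locally
nilpotent ideal of $KG$.
\end{remark}

\section{Further questions}\label{questions}

The second example in Remark \ref{sharp} needs positive characteristic, and we
know of no such obstruction in characteristic zero. Our method cannot decide
whether there is one, since Condition \ref{no-shrinking} for all non-zero
ideals forces the algebra to be strongly prime.

\begin{question}
Is $\Q G$ semiprimitive for every non-amenable group $G$? Is it primitive when
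$G$ is also countable and ICC?
\end{question}

Over an uncountable field the first example in Remark \ref{sharp} disappears as
well \cite{Roseblade2}. Lemma \ref{ping-pong} is not available for amenable
groups, so a different source of simple modules would be needed for the
following.

\begin{question}
Is $\C G$ primitive for every countable amenable ICC group $G$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AD} C.~R. Abbott and F.~Dahmani, \emph{Property $P_{naive}$ for
acylindrically hyperbolic groups}, Math. Z. \textbf{291} (2019), 555--568.

\bibitem{AN} J.~Alexander and T.~Nishinaka, \emph{Non-noetherian groups and
primitivity of their group algebras}, J. Algebra \textbf{473} (2017), 221--246.

\bibitem{Amitsur} S.~A. Amitsur, \emph{On the semi-simplicity of group
algebras}, Michigan Math. J. \textbf{6} (1959), 251--253.

\bibitem{Bartholdi} L.~Bartholdi, \emph{Amenability of groups is characterized
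by Myhill's Theorem}, with an appendix by D.~Kielak, J. Eur. Math. Soc.
\textbf{21} (2019), 3191--3197.

\bibitem{BJ} C.~Bleak and K.~Juschenko, \emph{Ideal structure of the
$C^*$-algebra of Thompson group $T$}, arXiv preprint (2014); published in
Topological Methods in Group Theory, London Math. Soc. Lecture Note Series.

\bibitem{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa,
\emph{$C^*$-simplicity and the unique trace property for discrete groups},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry, \emph{Introductory
notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996),
215--256.

\bibitem{Formanek} E.~Formanek, \emph{Group rings of free products are
primitive}, J. Algebra \textbf{26} (1973), 508--511.

\bibitem{FS} E.~Formanek and R.~L. Snider, \emph{Primitive group rings}, Proc.
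Amer. Math. Soc. \textbf{36} (1972), 357--360.

\bibitem{Haagerup} U.~Haagerup, \emph{A new look at $C^*$-simplicity and the
unique trace property of a group}, Operator Algebras and Applications, Abel
Symposia \textbf{12}, Springer, 2016.

\bibitem{HL} D.~Handelman and J.~Lawrence, \emph{Strongly prime rings}, Trans.
Amer. Math. Soc. \textbf{211} (1975), 209--223.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for
groups which act properly and isometrically on Hilbert space}, Invent. Math.
\textbf{144} (2001), 23--74.

\bibitem{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced
$C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017),
247--267.

\bibitem{Kaplansky} I.~Kaplansky, \emph{``Problems in the theory of rings''
revisited}, Amer. Math. Monthly \textbf{77} (1970), 445--454.

\bibitem{Kennedy} M.~Kennedy, \emph{An intrinsic characterization of
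$C^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020),
1105--1119.

\bibitem{KL} S.-h. Kim and Y.~Lodha, \emph{A note on the proof of
nonamenability of $F$}, arXiv:2610.18360.

\bibitem{KLM} P.~H. Kropholler, P.~A. Linnell and J.~A. Moody,
\emph{Applications of a new $K$-theoretic theorem to soluble group rings},
Proc. Amer. Math. Soc. \textbf{104} (1988), 675--684.

\bibitem{LBMB} A.~Le~Boudec and N.~Matte~Bon, \emph{Subgroup dynamics and
$C^*$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{51} (2018), 557--602.

\bibitem{OO} A.~Yu. Olshanskii and D.~V. Osin, \emph{$C^*$-simple groups
without free subgroups}, Groups Geom. Dyn. \textbf{8} (2014), 933--983.

\bibitem{OpenAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint
(2026), github.com/openai/math.

\bibitem{PassmanPrim} D.~S. Passman, \emph{Primitive group rings}, Pacific J.
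Math. \textbf{47} (1973), 499--506.

\bibitem{PassmanBook} D.~S. Passman, \emph{The Algebraic Structure of Group
Rings}, Wiley, New York, 1977.

\bibitem{Powers} R.~T. Powers, \emph{Simplicity of the $C^*$-algebra associated
with the free group on two generators}, Duke Math. J. \textbf{42} (1975),
151--156.

\bibitem{Roseblade1} J.~E. Roseblade, \emph{Group rings of polycyclic groups},
J. Pure Appl. Algebra \textbf{3} (1973), 307--328.

\bibitem{Roseblade2} J.~E. Roseblade, \emph{Prime ideals in group rings of
polycyclic groups}, Proc. London Math. Soc. \textbf{36} (1978), 385--447.

\bibitem{SolieHyp} B.~B. Solie, \emph{Primitivity of group rings of
non-elementary torsion-free hyperbolic groups}, J. Algebra \textbf{493} (2018),
438--443.

\bibitem{SolieF} B.~B. Solie, \emph{A note on the FC-center of Thompson's group
$F$}, arXiv:2608.13620.

\end{thebibliography}

\end{document}
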